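\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,amscd}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Zp}{\mathbf Z_{(p)}}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sW}{\mathfrak W}
\newcommand{\sQ}{\mathfrak Q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}

\title{{\bf Norm varieties at the characteristic}}
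\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a field of characteristic $p>0$ and let $n\geq2$. We show that every nonzero symbol in the Kato--Milne cohomology group $H^n(k,\Z/p(n-1))$ has a norm variety, that is, a smooth projective $p$-generic splitting variety of dimension $p^{n-1}-1$, and that it has a Rost motive. This is deduced from a good reduction theorem for norm varieties in characteristic zero. The models are built from a weighted blow-up of the cyclic power and a twist that removes an inseparability. No form of resolution of singularities in positive or mixed characteristic is assumed.
\end{abstract}
{\small\tableofcontents}

\section{Introduction}

Norm varieties are the geometric input to the Rost--Voevodsky proof of the Bloch--Kato conjecture. For a mod $p$ symbol over a field of characteristic zero, they were constructed by Rost \cite{Rost,SJ,HW}, and Voevodsky found in their motives a direct summand of rank $p$, the Rost motive \cite{V}. The construction depends on Hironaka's theorem, and later work on these varieties, such as \cite{KM,WZ}, keeps the hypothesis on the characteristic. In this paper we construct norm varieties and Rost motives when the characteristic is the prime $p$ itself.

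Let $k$ be a field of characteristic $p$. The group that plays the role of Galois cohomology is the Kato--Milne group
\[
H^n(k)=H^n_{\mathrm{\acute et}}(k,\Z/p(n-1))
=\operatorname{coker}\bigl(\wp\colon\Omega_k^{n-1}\to\Omega_k^{n-1}/d\Omega_k^{n-2}\bigr),
\]
where $\wp$ is the inverse Cartier operator minus the identity. A \emph{symbol} is the class of a form
\[
c\,\frac{da_1}{a_1}\wedge\dots\wedge\frac{da_{n-1}}{a_{n-1}},\qquad c\in k,\quad a_i\in k^\times.
\]
For a smooth projective variety $X$ of dimension $d$, let $s_d(X)$ be the degree of the sum of the $d$th powers of the Chern roots of its tangent bundle. We prove the following.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic $p$ and $\alpha\in H^n(k)$ a nonzero symbol, $n\geq2$. Put $d=p^{n-1}-1$ and $b=d/(p-1)$. There is a smooth, projective, geometrically integral $k$-variety $X$ of dimension $d$ with the following properties.
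\begin{enumerate}
\item For every field extension $F/k$, we have $\alpha_F=0$ if and only if $X_F$ has a closed point of degree prime to $p$.
\item $s_d(X)\not\equiv0\pmod{p^2}$.
\item The Chow motive of $X$ with $\Zp$-coefficients has a direct summand $\cR$ such that
\[
\cR_F\cong\bigoplus_{i=0}^{p-1}\Zp(bi)[2bi]
\]
for every $F/k$ with $\alpha_F=0$.
\end{enumerate}
\end{theorem}

Varieties of this kind were available in the cases governed by algebraic groups. For $n=2$ there are the Severi--Brauer varieties, and for $p=2$ the quadrics of Pfister neighbors. For $n=3$ one compactifies a reduced norm equation; see \cite{Gille} for this equation in characteristic $p$. The norms of Albert algebras provide candidates for $(p,n)=(3,4)$. We know of no earlier construction beyond these cases. The other main tool in Voevodsky's argument, the motivic Steenrod operations, has been developed at the characteristic in \cite{Primozic,AE,BH}. Our proof does not use those results.

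Theorem~\ref{thm:main} follows by specialization from a statement in mixed characteristic. Symbols in characteristic zero are recalled in \S\ref{sub:symbols}.

\begin{theorem}\label{thm:goodred}
Let $R$ be a discrete valuation ring of characteristic zero which contains a primitive $p$th root of unity and has infinite residue field. Let $n\geq2$, $\chi\in H^1_{\mathrm{\acute et}}(R,\Z/p)$, and $a_1,\dots,a_{n-1}\in R^\times$. Suppose that the symbol $(\chi,a_1,\dots,a_{n-1})$ is nonzero over the fraction field of $R$. Then it has a norm variety which is the generic fiber of a smooth projective $R$-scheme.
\end{theorem}

Rost's construction is inductive. Given a norm variety $X$ for $\alpha$, a norm variety for $\alpha\cup a$ is obtained, up to a cover of degree prime to $p$, as a smooth projective model of
\begin{equation}\label{eq:rost}
\{(x_i,z_i)_{i\in\Z/p}\in(X\times\Gm)^p\mid z_0\cdots z_{p-1}=a\}\big/(\Z/p).
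\end{equation}
Two things go wrong in residue characteristic $p$.
\begin{enumerate}
\item[(a)] The quotient singularities along the diagonal are wild. Alterations do not help, because property (1) is only preserved by covers of degree prime to $p$, and $p$ is the prime that Gabber's theorem excludes.
\item[(b)] On the diagonal the equation reads $z^p=a$, which is inseparable. The ground field is necessarily imperfect, so that even a resolution of singularities would produce a regular model, and not necessarily a smooth one.
\end{enumerate}

For (a), we blow up the diagonal with weights $1,\dots,p-1$, using a filtration that is defined over $\Z[\zeta_p]$. The fixed scheme becomes a Cartier divisor, and an argument of Kir\'aly and L\"utkebohmert \cite{KL} shows that the quotient is a smooth tame stack. Related techniques for quotients by $\Z/p$ and $\alpha_p$ appear in \cite{Totaro,Posva}. For (b), we let $a$ vary by norms from the \'etale algebra defined by $\chi$. This leaves the symbol unchanged and makes the total space smooth, at the cost of $p-1$ extra dimensions. We remove the stack structure with Bergh's destackification theorem \cite{Bergh}, and we remove the extra dimensions by taking a general complete intersection whose class is congruent modulo $p^2$ to that of a fiber.

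In \S\ref{sec:background} we state the results that we use from the literature. Theorems~\ref{thm:main} and~\ref{thm:goodred} are proved in \S\ref{sec:main}, assuming the existence of the smooth family described in Theorem~\ref{thm:family}. That family is constructed in \S\ref{sec:construction}. In \S\ref{sec:applications} we show that $\cR$ is indecomposable and depends only on $\alpha$, and that the dimension in Theorem~\ref{thm:main} cannot be lowered.

\section{Background}\label{sec:background}

Throughout, $p$ is a prime number and $C$ is a cyclic group of order $p$ with a generator $\sigma$.

\subsection{Symbols and splitting varieties}\label{sub:symbols}

For any field $F$ we write $H^n(F)=H^n_{\mathrm{\acute et}}(F,\Z/p(n-1))$. The sum of these groups is a module over Milnor $K$-theory. A \emph{symbol} is a class
\[
(\chi,a_1,\dots,a_{n-1})=\chi\cup a_1\cup\dots\cup a_{n-1},\qquad \chi\in H^1(F,\Z/p),\quad a_i\in F^\times.
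\]
In characteristic $p$, this agrees with the definition in the introduction by Artin--Schreier theory. If $F$ has characteristic zero and contains a primitive $p$th root of unity, the norm residue theorem identifies $H^n(F)$ with $K_n^M(F)/p$, and symbols correspond to symbols. A field extension, or an \'etale algebra, \emph{splits} a class if the class vanishes over it.

\begin{definition}\label{def:norm}
Let $\alpha\in H^n(k)$ be a nonzero symbol, $n\geq2$. A \emph{norm variety} for $\alpha$ is a smooth, projective, geometrically integral $k$-variety $X$ of dimension $p^{n-1}-1$ such that, for every field extension $F/k$, we have $\alpha_F=0$ if and only if $X_F$ has a closed point of degree prime to $p$.
\end{definition}

In characteristic zero, the ``if'' part is equivalent to $\alpha_{k(X)}=0$. Indeed, a constant class that vanishes at the generic point of a smooth variety vanishes at every point by specialization, and extensions of degree prime to $p$ induce injections on $H^n$. Thus Definition~\ref{def:norm} agrees with the definition in \cite{SJ,KM}.

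\subsection{Results in characteristic zero}

A field is \emph{$p$-special} if all its finite extensions have degree a power of $p$.

\begin{theorem}[Rost, Voevodsky]\label{thm:RV}
Let $K$ be a field of characteristic zero containing a primitive $p$th root of unity, and let $\alpha\in H^n(K)$ be a nonzero symbol, $n\geq2$. Put $d=p^{n-1}-1$ and $b=d/(p-1)$.
\begin{enumerate}
\item Every norm variety $X$ for $\alpha$ satisfies $s_d(X)\not\equiv0\pmod{p^2}$.
\item Let $a\in K^\times$ with $\alpha\cup a\neq0$, and let $F/K$ be a $p$-special field that splits $\alpha\cup a$. Then there is an \'etale $F$-algebra $L$ of degree $p$ that splits $\alpha$ and such that $a\in N_{L/F}(L^\times)$.
\item The Chow motive with $\Zp$-coefficients of a norm variety for $\alpha$ has a direct summand that becomes isomorphic to $\bigoplus_{i=0}^{p-1}\Zp(bi)[2bi]$ over every field that splits $\alpha$.
\end{enumerate}
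\end{theorem}

Assertion (1) is part of \cite[Theorem 1.21]{SJ}. Assertion (2) says that the splitting variety of \cite[\S2]{SJ} is $p$-generic \cite[Theorem 2.4]{SJ}; it rests on Rost's norm principle \cite{HW}. For (3), see \cite[\S\S5--6]{V} and \cite[Appendix RM]{KM}.

We also need Rost's degree formula \cite{Merkurjev}, \cite[\S3]{SJ}. Let $f\colon Y\to X$ be a morphism of smooth projective integral $K$-varieties, both of dimension $d=p^{n-1}-1$. Then $s_d(X)$ and $s_d(Y)$ are divisible by $p$. If every closed point of $X$ has degree divisible by $p$, then
\begin{equation}\label{eq:degree}
s_d(Y)\equiv\deg(f)\,s_d(X)\pmod{p^2},
\end{equation}
where $\deg(f)=0$ if $f$ is not dominant.

\subsection{Lifting and specialization}

\begin{theorem}[Kato {\cite[Theorem 3]{Kato}}]\label{thm:kato}
Let $R$ be a complete discrete valuation ring with fraction field $K$ of characteristic zero and residue field $k$ of characteristic $p$. There is an injective homomorphism $H^n(k)\to H^n(K)$ which, for $\chi\in H^1_{\mathrm{\acute et}}(R,\Z/p)$ and $a_i\in R^\times$, sends $(\bar\chi,\bar a_1,\dots,\bar a_{n-1})$ to $(\chi,a_1,\dots,a_{n-1})$.
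\end{theorem}

The next lemma is standard.

\begin{lemma}\label{lem:index}
Let $\cX$ be a smooth projective scheme over a complete discrete valuation ring $R$. The special fiber of $\cX$ has a closed point of degree prime to $p$ if and only if the generic fiber has one.
\end{lemma}

\begin{proof}
A finite scheme of degree prime to $p$ over a field has a point of degree prime to $p$. So it suffices to extend each closed point of either fiber to a finite flat $R$-scheme mapping to $\cX$. For a point of the generic fiber, take its closure. For a point $x$ of the special fiber, lift a regular system of parameters of that fiber at $x$ to $\cO_{\cX,x}$. The quotient of $\cO_{\cX,x}$ by the lifts is flat and quasi-finite over $R$, and it is finite because $R$ is complete.
\end{proof}

\subsection{Destackification}

An algebraic stack with finite inertia and diagonalizable geometric stabilizers is tame in the sense of \cite{AOV}. The stabilizers are allowed to be nonreduced.

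\begin{theorem}[Bergh {\cite[Theorem 1.2]{Bergh}}]\label{thm:bergh}
Let $\sW$ be a tame stack with diagonalizable geometric stabilizers which is smooth and of finite presentation over a quasi-compact scheme $S$. There is a birational morphism $\sW'\to\sW$, composed of blow-ups in smooth centers and root constructions along smooth divisors, such that the coarse space of $\sW'$ is smooth over $S$.
\end{theorem}

When $S$ is Noetherian, the induced morphism of coarse spaces is projective. Indeed, a root construction does not change the coarse space. If $\pi$ denotes the map from a tame stack to its coarse space, the blow-up of an ideal $\mathcal I$ has coarse space $\Proj\bigoplus_j\pi_*\mathcal I^j$, and this graded algebra is of finite type.

\section{Main results}\label{sec:main}

In this section and the next, $R$ is a discrete valuation ring of characteristic zero with fraction field $K$, and $\zeta\in R$ is a primitive $p$th root of unity.

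\subsection{A smooth family of splitting varieties}

Let $X$ be a smooth, projective, geometrically integral variety of dimension $e>0$ over a field $F$, and let $a\in F^\times$. Let $\Delta\subset X^p$ be the small diagonal, and put
\[
Z(X,a)=\{(x,z)\in(X^p\smallsetminus\Delta)\times\Gm^p\mid z_0\cdots z_{p-1}=a\}/C,
\]
where $C$ permutes both sets of coordinates cyclically. This is the free part of the quotient~\eqref{eq:rost}. It is smooth and geometrically integral, of dimension $pe+p-1$.

If $T$ is a finite \'etale $R$-algebra of degree $p$, we write $\PP(T)\cong\PP^{p-1}_R$ for the space of lines in $T$ and $N$ for the norm of $T$. The geometric work in this paper goes into the following statement, which is proved in \S\ref{sec:construction}.

\begin{theorem}\label{thm:family}
Let $\cX$ be a smooth projective $R$-scheme whose generic fiber $X$ is geometrically integral of positive dimension. Let $a\in R^\times$ and let $T$ be a finite \'etale $R$-algebra of degree $p$. There exist a smooth projective $R$-scheme $\cW$ with geometrically integral generic fiber, a morphism $g\colon\cW\to\PP(T)$, and a dense open subset $U\subset\PP(T)_K$ on which $N$ does not vanish, with the following property. For every field extension $F/K$ and every $t\in(T\otimes_RF)^\times$ with $[t]\in U(F)$, the fiber $g^{-1}[t]$ is smooth, geometrically integral, and birational to $Z(X_F,a/N(t))$.
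\end{theorem}

Note that $g$ is not claimed to be smooth, even generically, on the special fiber.

\subsection{Recognizing norm varieties}

The two lemmas of this subsection take place over $K$. They are variants of arguments of Rost; see \cite{Rost,SJ}.

\begin{lemma}\label{lem:cyclic}
Let $X$ be a norm variety for a nonzero symbol $\alpha\in H^n(K)$.
\begin{enumerate}
\item For every $F/K$ and $a\in F^\times$, the function field of $Z(X_F,a)$ splits $\alpha\cup a$.
\item If $a\in K^\times$ and $\alpha\cup a\neq0$, then every smooth projective integral variety $Z$ birational to $Z(X,a)$ is a norm variety for $\alpha\cup a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $E$ be the function field of $X_F^p\times\{z_0\cdots z_{p-1}=a\}$, so that $E^C$ is the function field of $Z(X_F,a)$. The field $E$ splits $\alpha$, and $a=N_{E/E^C}(z_0)$. By the projection formula, $\alpha\cup a$ vanishes over $E^C$.

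(2) The variety $Z$ is geometrically integral of dimension $p^n-1$, and its function field splits $\alpha\cup a$. Every field of characteristic zero has a $p$-special algebraic extension whose finite subextensions have degree prime to $p$. It is therefore enough to show that $Z(F)\neq\varnothing$ when $F$ is $p$-special and splits $\alpha\cup a$.

Let $L$ be given by Theorem~\ref{thm:RV}~(2). As $F$ is $p$-special, $L$ is either split or a cyclic field extension, so we can regard $\Spec L$ as a $C$-torsor. The factors of $L$ are $p$-special and split $\alpha$, whence $X(L)\neq\varnothing$. The twist of $X_F^p\times\{z_0\cdots z_{p-1}=a\}$ by this torsor is
\[
\Res_{L/F}(X_L)\times\{z\in\Res_{L/F}\Gm\mid N_{L/F}(z)=a\}.
\]
It is smooth and integral, it has an $F$-point, and it has a rational map to $Z_F$. The Lang--Nishimura lemma gives $Z(F)\neq\varnothing$.
\end{proof}

\begin{lemma}\label{lem:recognition}
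Let $X$ be a norm variety of dimension $d$ for a nonzero symbol $\alpha$ over $K$. Let $Y$ be a smooth, projective, geometrically integral $K$-variety of dimension $d$ such that $\alpha_{K(Y)}=0$ and $s_d(Y)\not\equiv0\pmod{p^2}$. Then $Y$ is a norm variety for $\alpha$.
\end{lemma}

\begin{proof}
The closed points of $X$ and $Y$ split $\alpha$, so their degrees are divisible by $p$. The variety $X$ has a point over an extension of $K(Y)$ of degree prime to $p$. By resolution of singularities over $K$, there is a smooth projective integral variety $Y'$ of dimension $d$ with morphisms $h\colon Y'\to Y$ and $f\colon Y'\to X$, where $\deg(h)$ is prime to $p$. By~\eqref{eq:degree},
\[
\deg(f)\,s_d(X)\equiv s_d(Y')\equiv\deg(h)\,s_d(Y)\not\equiv0\pmod{p^2}.
\]
Since $p$ divides $s_d(X)$, the degree of $f$ is prime to $p$. If $F$ splits $\alpha$ and $x\in X_F$ is a closed point of degree prime to $p$, then $h_*f^*[x]$ is a zero-cycle on $Y_F$ of degree prime to $p$.
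\end{proof}

\subsection{Good reduction}

We prove Theorem~\ref{thm:goodred} by induction on $n$. Let $T$ be the \'etale $R$-algebra defined by $\chi$. For $n=2$, take the Severi--Brauer scheme of the cyclic Azumaya algebra $(\chi,a_1)$.

For the inductive step, let $\alpha=(\chi,a_1,\dots,a_{n-1})$ and $a\in R^\times$, and suppose that $\alpha\cup a\neq0$ over $K$. Then $\alpha\neq0$, so there is a smooth projective $R$-scheme $\cX$ whose generic fiber $X$ is a norm variety for $\alpha$. Let $g\colon\cW\to\PP(T)$ and $U$ be given by Theorem~\ref{thm:family}. Put $W=\cW_K$ and $d=p^n-1$, so that $\dim W=d+p-1$.

For every $F/K$ and $t\in(T\otimes_RF)^\times$ we have $\chi\cup N(t)=0$, and hence
\[
\alpha\cup(a/N(t))=\alpha\cup a\quad\text{in }H^{n+1}(F).
\]
Apply Lemma~\ref{lem:cyclic}~(1) to the generic fiber of $g$. It shows that $K(W)$ splits $\alpha\cup a$, and therefore so does the residue field of every point of $W$. Next choose a point $[t]\in U(K)$. By Lemma~\ref{lem:cyclic}~(2), the fiber $Z=g^{-1}[t]$ is a norm variety for $\alpha\cup a$. In particular $s_d(Z)\not\equiv0\pmod{p^2}$, by Theorem~\ref{thm:RV}~(1).

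Let $\mathcal H=g^*\cO(1)$ and let $\mathcal A$ be a very ample line bundle on $\cW$. As $\mathcal H$ is globally generated, the line bundle
\[
\mathcal L=\mathcal H\otimes\mathcal A^{\otimes p^2}
\]
is very ample; use it to embed $\cW$ in a projective space over $R$. The residue field is infinite, so Bertini's theorem gives $p-1$ hyperplanes over it that cut the special fiber of $\cW$ in a smooth subscheme of codimension $p-1$. Lift these hyperplanes to $R$, and let $\cY$ be their intersection with $\cW$. By the Jacobian criterion, $\cY$ is smooth over $R$ of relative dimension $d$ along its special fiber. Being proper, it is so everywhere. Its generic fiber $Y$ is a positive-dimensional smooth complete intersection of ample divisors in $W$, so it is geometrically integral. Moreover $K(Y)$ splits $\alpha\cup a$, because $Y\subset W$.

It remains to compare characteristic numbers. Let $s\in\mathrm{CH}^d(W)$ be the sum of the $d$th powers of the Chern roots of the tangent bundle of $W$. A smooth $d$-dimensional complete intersection in $W$ of $p-1$ divisors of class $\lambda$ has $s_d$ equal to
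\[
\deg\bigl((s-(p-1)\lambda^d)\cdot\lambda^{p-1}\bigr).
\]
This applies to $Z$ with $\lambda=c_1(\mathcal H)$, and to $Y$ with $\lambda=c_1(\mathcal H)+p^2c_1(\mathcal A)$. Hence $s_d(Y)\equiv s_d(Z)\not\equiv0\pmod{p^2}$. By Lemma~\ref{lem:recognition}, $Y$ is a norm variety for $\alpha\cup a$. This proves Theorem~\ref{thm:goodred}.

\subsection{Proof of the main theorem}\label{sub:proofmain}

Let $k$ and $\alpha$ be as in Theorem~\ref{thm:main}. Since $\alpha\neq0$ and $n\geq2$, the field $k$ is imperfect, and so it is infinite. Let $R$ be obtained from a Cohen ring of $k$ by adjoining a primitive $p$th root of unity. This is a complete discrete valuation ring with residue field $k$. Lift the entries of $\alpha$ to $\chi\in H^1_{\mathrm{\acute et}}(R,\Z/p)$ and $a_i\in R^\times$. The symbol $\tilde\alpha=(\chi,a_1,\dots,a_{n-1})\in H^n(K)$ is nonzero by Theorem~\ref{thm:kato}. Let $\cX$ be the $R$-scheme given by Theorem~\ref{thm:goodred}, and let $X=\cX_k$. Then $X$ is smooth and projective of dimension $d$, and it is geometrically connected because $\cX_K$ is.

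Let $F/k$ be any field extension. By \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}, there is a flat local homomorphism from $R$ to a complete discrete valuation ring $R'$ that induces $k\subset F$ on residue fields. Let $K'$ be the fraction field of $R'$. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $\alpha_F=0$;
\item[(ii)] $\tilde\alpha_{K'}=0$;
\item[(iii)] $\cX_{K'}$ has a closed point of degree prime to $p$;
\item[(iv)] $X_F$ has a closed point of degree prime to $p$.
\end{enumerate}
The successive equivalences are Theorem~\ref{thm:kato}, Definition~\ref{def:norm}, and Lemma~\ref{lem:index}. This proves (1). Assertion (2) follows from Theorem~\ref{thm:RV}~(1), as Chern numbers are constant in smooth projective families.

For (3), let $\tilde\pi$ be the projector on $\cX_K$ given by Theorem~\ref{thm:RV}~(3). Specialization of cycles on smooth projective $R$-schemes is compatible with composition of correspondences \cite[\S20.3]{Fulton}. Thus $\tilde\pi$ specializes to a projector $\pi$ on $X$, and we put $\cR=(X,\pi)$. Specialization is computed by extending a cycle over $R$ and restricting it to the special fiber, so it commutes with the base change $R\to R'$. If $\alpha_F=0$, then $\tilde\alpha_{K'}=0$, and there are mutually inverse correspondences between $(\cX_{K'},\tilde\pi)$ and $\bigoplus_i\Zp(bi)[2bi]$. Their specializations give the required isomorphism over $F$. This completes the proof of Theorem~\ref{thm:main}.

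\begin{remark}
Theorem~\ref{thm:goodred} places no condition on the residue characteristic, and the analogue of Theorem~\ref{thm:kato} away from $p$ is classical. The same proof therefore gives Theorem~\ref{thm:main} over every field of positive characteristic that contains a primitive $p$th root of unity.
\end{remark}

\section{Construction of the smooth family}\label{sec:construction}

We now prove Theorem~\ref{thm:family}. Products of schemes are taken over $R$. We use several times that smoothness over $R$ descends along flat surjective morphisms of finite presentation \cite[IV, 17.7.7]{EGA}.

\subsection{The weighted quotient}\label{sub:weighted}

Define elements of the group ring $R[C]$ by
\[
\delta_0=1,\qquad\delta_j=(\sigma-1)(\sigma-\zeta)\cdots(\sigma-\zeta^{j-1})\quad(1\leq j\leq p).
\]
They satisfy $\delta_p=\sigma^p-1=0$ and
\begin{equation}\label{eq:delta}
\sigma\delta_j=\zeta^j\delta_j+\delta_{j+1}\qquad(0\leq j<p).
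\end{equation}
Let $B$ be an $R$-algebra of finite type with an action of $C$. Put $I_j=B$ for $j\leq0$. For $j>0$, let $I_j$ be the ideal generated by the products
\[
\delta_{j_1}(b_1)\cdots\delta_{j_r}(b_r),\qquad b_i\in B,\quad 1\leq j_i<p,\quad j_1+\dots+j_r\geq j.
\]
The $B$-algebra $\bigoplus_{j\geq0}I_j$ is generated in degrees less than $p$, so it is of finite type. Let $\sigma$ act on its part of degree $j$ by $\zeta^{-j}\sigma$. The ring of invariants is
\[
A=\bigoplus_{j\geq0}A_j,\qquad A_j=\{f\in I_j\mid\sigma f=\zeta^jf\},
\]
and it is of finite type over $A_0=B^C$. Since the operators $\delta_j$ are $B^C$-linear, the formation of $A$ commutes with flat base change on $B^C$.

Hence, if $V$ is a quasi-projective $R$-scheme with an action of $C$, we obtain a sheaf of graded algebras $A$ on $V/C$.

\begin{definition}
Let $E(V)$ be the complement of the zero locus of $A_{>0}$ in $\Spec_{V/C}A$. The \emph{weighted quotient} of $V$ is the stack $\sQ(V)=[E(V)/\Gm]$.
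\end{definition}

Thus $\sQ(V)$ is the stack-theoretic Proj of $A$. The action of $\Gm$ on $E(V)$ is proper, and the coarse space $\Proj A$ is projective over $V/C$. The construction commutes with flat base change on $V/C$. In particular, an action of a flat affine group scheme on $V$ that commutes with $C$ induces an action on $E(V)$ that commutes with $\Gm$.

If $C$ acts freely on $V$, then $\sQ(V)=V/C$. Indeed, every $I_j$ is then the unit ideal, $V\to V/C$ is an \'etale torsor, and $A$ is the symmetric algebra of the line bundle $A_1$.

\subsection{Smoothness for cyclic powers}

\begin{proposition}\label{prop:smooth}
Let $S$ be a smooth quasi-projective $R$-scheme of relative dimension $e>0$, and let $C$ permute the factors of $S^p$ cyclically. Then $\sQ(S^p)$ is smooth over $R$.
\end{proposition}

\begin{proof}
The action is free away from the diagonal, so we may work near a point of the diagonal. Choose \'etale coordinates $x_1,\dots,x_e$ on $S$ near that point, regard them as functions on the first factor of $S^p$, and put
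\[
x_{r,i}=\delta_i(x_r)\qquad(1\leq r\leq e,\quad 0\leq i<p).
\]
The $\delta_i$ are obtained from the $\sigma^i$ by a unitriangular change of basis, so the $x_{r,i}$ are \'etale coordinates on $S^p$. The functions $x_{r,i}$ with $i>0$ generate the same ideal as the functions $\sigma^ix_r-x_r$. The diagonal is open and closed in the zero scheme of that ideal. We may therefore choose a $C$-stable affine neighborhood $\Spec B$ of our point on which the $x_{r,i}$ with $i>0$ generate the ideal of the diagonal.

\emph{Step 1: the filtration.} Give $x_{r,i}$ weight $i$, and let $J_j\subset B$ be the ideal generated by the monomials of weight at least $j$. We claim that $I_j=J_j$. The inclusion $J_j\subset I_j$ is clear. Since $J_1$ is the ideal of the diagonal, $\sigma b\equiv b\pmod{J_1}$ for all $b\in B$. By~\eqref{eq:delta}, $\sigma$ preserves each $J_j$, and $\sigma m\equiv\zeta^jm\pmod{J_{j+1}}$ for every monomial $m$ of weight $j$. It follows that $(\sigma-\zeta^j)J_j\subset J_{j+1}$. Hence $\delta_j(B)\subset J_j$, which proves the claim.

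\emph{Step 2: the extended Rees algebra.} Let
\[
\widetilde B=B[u,\,y_{r,i}]/(x_{r,i}-u^iy_{r,i}),\qquad 1\leq r\leq e,\quad 1\leq i<p,
\]
and write $y_{r,0}=x_{r,0}$ and $y_{r,p}=0$. The ring $\widetilde B$ is \'etale over the polynomial ring in $u$ and the $y_{r,i}$, $0\leq i<p$. It is thus smooth over $R$, and $u$ is not a zero divisor in it. By Step~1, its image in $\widetilde B[u^{-1}]=B[u^{\pm1}]$ is
\[
\widetilde B=\bigoplus_{j\in\Z}I_ju^{-j}.
\]
We place $I_ju^{-j}$ in degree $j$, and we extend the action of $C$ by $\sigma u=\zeta u$. Then $A$ is the part of $\widetilde B^C$ in nonnegative degrees. Equation~\eqref{eq:delta} becomes
\begin{equation}\label{eq:y}
\sigma y_{r,i}=y_{r,i}+\zeta^{-i}u\,y_{r,i+1}\qquad(0\leq i<p).
\end{equation}
As $J_1\subset u\widetilde B$, the group $C$ acts trivially on $\widetilde B/u\widetilde B$.

Let $D\subset\Spec\widetilde B$ be the open subset where some homogeneous element of positive degree does not vanish. Equivalently, some $y_{r,i}$ with $i>0$ does not vanish. A homogeneous element of positive degree is a root of a monic polynomial whose other coefficients lie in $A_{>0}$. So $D$ is also the complement of the zero locus of $A_{>0}$. For homogeneous $f\in A_{>0}$ we have $\widetilde B^C[f^{-1}]=A[f^{-1}]$. Therefore
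\[
E(\Spec B)=D/C.
\]
Since $D$ is smooth over $R$, it suffices to show that the finite surjection $D\to D/C$ is flat.

\emph{Step 3: flatness.} The part of $D$ where $u\neq0$ lies over the complement of the diagonal, so the action is free there. Let $\xi\in D$ be a point where $u$ vanishes. It is fixed by $C$. Its local ring $\cO$ is a domain, and $\cO^C$ is the local ring of its image in $D/C$. We show that $\cO$ is free over $\cO^C$. The fixed scheme is the Cartier divisor $u=0$, so this is the situation of \cite[Theorem 2]{KL}; we give the short argument.

Choose $i>0$ and $r$ such that $y_{r,i}$ is a unit at $\xi$, and put $y=y_{r,i-1}$. By~\eqref{eq:y}, $\sigma y-y=cu$ with $c\in\cO^\times$. For $0<j<p$ we get
\[
\sigma^jy-y\equiv(1+\zeta+\dots+\zeta^{j-1})\,cu\pmod{u^2}.
\]
The sum $1+\zeta+\dots+\zeta^{j-1}$ is a unit of $\Z[\zeta]$. Thus the difference of any two of $y,\sigma y,\dots,\sigma^{p-1}y$ is a unit times $u$, and the Vandermonde determinant $\det(\sigma^jy^l)_{0\leq j,l<p}$ is a unit times $u^{p(p-1)/2}$.

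On the other hand, $(\sigma-\zeta^j)(u^j\cO)\subset u^{j+1}\cO$, so that $\delta_j(\cO)\subset u^j\cO$. For arbitrary $b_0,\dots,b_{p-1}\in\cO$, row operations then give
\[
\det(\sigma^jb_l)=\det(\delta_jb_l)\in u^{p(p-1)/2}\cO.
\]
By Cramer's rule, for each $b\in\cO$ the linear system
\[
\sigma^jb=\sum_{l=0}^{p-1}c_l\,\sigma^jy^l\qquad(j\in\Z/p)
\]
has a unique solution $(c_l)$, and this solution lies in $\cO$. Applying $\sigma$ permutes the equations, so the $c_l$ are invariant. Hence $1,y,\dots,y^{p-1}$ is a basis of $\cO$ over $\cO^C$.
\end{proof}

\subsection{Imposing the norm equation}

Let $\cX$, $a$, and $T$ be as in Theorem~\ref{thm:family}. Let $P=\Proj R[v_0,\dots,v_{p-1}]$ and write $v_p=av_0$. We let $C$ and $\mu_p$ act on $P$ by
\[
\sigma(v_i)=v_{i+1},\qquad\eta(v_i)=\eta^iv_i\qquad(\eta\in\mu_p).
\]
These substitutions commute up to a scalar, so the two actions on $P$ commute. The functions $z_i=v_{i+1}/v_i$, for $0\leq i<p$, identify the open subset $P^\circ=\{v_0\cdots v_{p-1}\neq0\}$ with
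\[
\{z\in\Gm^p\mid z_0\cdots z_{p-1}=a\}.
\]
The group $C$ permutes the $z_i$ cyclically, and $\eta\in\mu_p$ multiplies each of them by $\eta$. No geometric point outside $P^\circ$ is fixed by $\sigma$, since the indices of its vanishing coordinates form a nonempty proper subset of $\Z/p$.

Put $V=\cX^p\times P$ and $V^\circ=\cX^p\times P^\circ$, where $C$ acts diagonally and $\mu_p$ acts on the second factor. The stack $\sQ(V)$ need not be smooth over $R$; this is problem (b) of the introduction. However, we have the following.

\begin{lemma}\label{lem:modmu}
The stack $[\sQ(V)/\mu_p]$ is smooth over $R$.
\end{lemma}

\begin{proof}
The scheme $V$ is covered by $V^\circ$ and the open subset on which $C$ acts freely. Both are stable under $C\times\mu_p$. Over the second one, $\sQ(V)$ is smooth, and hence so is its quotient stack. For the first one, consider the cartesian square
\[
\begin{CD}
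V^\circ\times\Gm @>{(x,z,\lambda)\,\mapsto\,(x_i,\lambda z_i)_i}>> (\cX\times\Gm)^p\\
@V{\lambda}VV @VVV\\
\Gm @>>{\lambda\,\mapsto\,a\lambda^p}> \Gm,
\end{CD}
\]
where the right vertical map is the product of the $\Gm$-coordinates. That map is $C$-invariant, and the bottom map is a $\mu_p$-torsor. Since $\sQ$ commutes with flat base change,
\[
\sQ(V^\circ)\times\Gm\to\sQ((\cX\times\Gm)^p)
\]
is a $\mu_p$-torsor, for the given action on $\sQ(V^\circ)$ and the action $\lambda\mapsto\eta^{-1}\lambda$ on $\Gm$. It follows that $\sQ((\cX\times\Gm)^p)$ is a $\Gm$-torsor over $[\sQ(V^\circ)/\mu_p]$. It is smooth by Proposition~\ref{prop:smooth}, and therefore so is $[\sQ(V^\circ)/\mu_p]$.
\end{proof}

\subsection{End of the proof}

Let $M=(\Res_{T/R}\mu_p)/\mu_p$. This is a finite group scheme of multiplicative type, which acts on $\PP(T)$ by multiplication. Since $T$ has degree $p$, the norm is trivial on the subgroup $\mu_p$, and it induces a surjection $N\colon M\to\mu_p$. Let $M'$ be the kernel. We let $M$ act on $\sQ(V)$ through $N$ and put
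\[
\sW=[(\sQ(V)\times\PP(T))/M]=[\sQ(V)/\mu_p]\times_{B\mu_p}[\PP(T)/M].
\]
The morphism $[\PP(T)/M]\to B\mu_p$ is smooth, because its pullback along the flat cover $\Spec R\to B\mu_p$ is the smooth stack $[\PP(T)/M']$. By Lemma~\ref{lem:modmu}, $\sW$ is smooth over $R$.

The stack $\sW$ is the quotient of $E(V)\times\PP(T)$ by a proper action of $\Gm\times M$. It therefore has finite inertia and diagonalizable geometric stabilizers. It is irreducible, because $V$ is integral and so $A$ is a sheaf of domains. Its coarse space $(\Proj A\times\PP(T))/M$ is projective over $R$. Theorem~\ref{thm:bergh} gives a birational morphism $\sW'\to\sW$ such that the coarse space $\cW$ of $\sW'$ is smooth and projective over $R$.

The $p$th power map of the algebra $T$ defines a morphism
\[
\varphi\colon\PP(T)\to\PP(T),\qquad[w]\mapsto[w^p].
\]
It is $M$-invariant, so it induces $\sW\to\PP(T)$ and hence $g\colon\cW\to\PP(T)$. Over the torus $\Theta=(\Res_{T/R}\Gm)/\Gm\subset\PP(T)$, the map $\varphi$ is an $M$-torsor. Thus $\sW_K$ contains the dense open subscheme
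\[
W^\circ=(Z(X,a)\times_K\Theta_K)/M,
\]
which is geometrically integral. In particular $\cW_K$ is geometrically integral.

Let $F/K$ be a field extension and $t\in(T\otimes_RF)^\times$. The fiber of $\varphi$ over $[t]$ is the quotient of the scheme $\{w^p=t\}$ by $\mu_p$. Its quotient by $M'$ is the $\mu_p$-torsor $\{s^p=N(t)\}$, via $s=N(w)$. The fiber of $W^\circ$ over $[t]$ is therefore
\[
\bigl(Z(X_F,a)\times_F\{s^p=N(t)\}\bigr)/\mu_p.
\]
The substitution $z_i'=z_i/s$ identifies it with $Z(X_F,a/N(t))$.

Finally, $\cW_K$ and $W^\circ$ have a common dense open subset $W^1$ over $\PP(T)_K$. As $K$ has characteristic zero, there is a dense open subset $U\subset\Theta_K$ over which $g$ is smooth. After shrinking $U$, we may assume that $W^1$ is dense in every fiber of $g$ over $U$. These fibers are then smooth, geometrically integral, and birational to the corresponding fibers of $W^\circ$. This proves Theorem~\ref{thm:family}.

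\section{Applications}\label{sec:applications}

In this section $k$ is a field of characteristic $p$ and $\alpha\in H^n(k)$ is a nonzero symbol, $n\geq2$. We fix $X$ and $\cR=(X,\pi)$ as in Theorem~\ref{thm:main}. Once these exist, the usual arguments with correspondences apply; compare \cite{KM} in characteristic zero.

\subsection{The Rost motive of a symbol}

Over an algebraic closure $\bar k$, an endomorphism $f$ of $\cR$ acts on the summand $\Zp(bi)[2bi]$ by a scalar $f_i\in\Zp$. The morphisms from the motive of $X_{\bar k}$ to $\Zp$ are the multiples of the structure map, and the morphisms from $\Zp(d)[2d]$ to it are the multiples of the fundamental class. Hence, if $f=\pi\gamma\pi$ for a $d$-dimensional cycle $\gamma$ on $X\times X$, then $f_0$ and $f_{p-1}$ are the degrees of $\gamma$ over the first and the second factor, respectively.

\begin{lemma}\label{lem:congruent}
For every $f\in\End(\cR)$, the scalars $f_0,\dots,f_{p-1}$ are congruent modulo $p$.
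\end{lemma}

\begin{proof}
Subtracting a scalar, we may assume that $f_0=0$. The trace $\sum_if_i^{p-1}$ of $f^{p-1}$ is the degree of a zero-cycle on $X\times X$, namely the intersection of $f^{p-1}$ with the diagonal. It is divisible by $p$, by Theorem~\ref{thm:main}~(1). Modulo $p$, this trace is the number of indices $i$ for which $f_i$ is a unit. That number is less than $p$, so it is zero.
\end{proof}

\begin{corollary}
The motive $\cR$ is indecomposable. Up to isomorphism, it depends only on $\alpha$.
\end{corollary}

\begin{proof}
The motive $\cR$ is a sum of Tate motives over the residue field of every point of $X$. An endomorphism with all $f_i=0$ therefore vanishes over these fields, and it is nilpotent by Rost's nilpotence lemma \cite[Theorem 67.1]{EKM}. If $f$ is idempotent, Lemma~\ref{lem:congruent} shows that the $f_i$ are all $0$ or all $1$. Then $f$ or $1-f$ is a nilpotent idempotent, so $\cR$ is indecomposable.

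For any $f$, the endomorphism $\prod_i(f-f_i)$ is nilpotent. If $f_0$ is a unit, then all the $f_i$ are units, and it follows that $f$ is invertible. Now let $X'$ and $\cR'$ also satisfy Theorem~\ref{thm:main} for $\alpha$. Each of $X$ and $X'$ has a closed point of degree prime to $p$ over the function field of the other. The closures of these points give morphisms $\cR\to\cR'$ and $\cR'\to\cR$. Both composites have $f_0$ a unit, so both are invertible.
\end{proof}

\subsection{Canonical dimension}

The \emph{canonical $p$-dimension} of $\alpha$ is the least integer $m$ with the following property: every field that splits $\alpha$ has a finite extension of degree prime to $p$ containing a splitting field of transcendence degree at most $m$ over $k$.

\begin{corollary}
The canonical $p$-dimension of $\alpha$ is $p^{n-1}-1$. In particular, no variety of smaller dimension has property \textup{(1)} of Theorem~\ref{thm:main}.
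\end{corollary}

\begin{proof}
The dimension of any variety with property (1) is an upper bound, because the residue fields of its points split $\alpha$. For the lower bound, suppose that $E/k(X)$ is finite of degree prime to $p$ and that a subfield $E_0\subset E$ of transcendence degree less than $d$ over $k$ splits $\alpha$. Choose a closed point of $X_{E_0}$ of degree prime to $p$. Pull it back to $X_E$, push it forward to $X_{k(X)}$, and take the closure in $X\times X$. The resulting cycle $\gamma$ has degree prime to $p$ over the first factor. Its projection to the second factor has dimension less than $d$, so its degree over that factor is zero. This contradicts Lemma~\ref{lem:congruent} for $f=\pi\gamma\pi$.
\end{proof}

\end{document}
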